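\documentclass[12pt]{article}

\usepackage{mathptmx}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}

\newcommand{\nid}{\noindent}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prb}{\mathbf{P}}
\newcommand{\wM}{\widetilde{M}}

\begin{document}

\title{\textbf{Manifolds isospectral to higher rank locally symmetric manifolds}}
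\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\nid We prove that a closed, real analytic, nonpositively curved manifold is locally symmetric as soon as it has the Laplace spectrum of a closed locally symmetric manifold of an absolutely simple Lie group of real rank at least two. Nothing is assumed about its topology or its distance from a symmetric metric. The main step is that no analytic manifold of rank one is isospectral to a locally symmetric manifold of higher rank. The invariant that separates the two cases is the constant term, for large time, in the mean length of the closed geodesic homotopic to a Brownian loop.
\end{abstract}

\nid keywords: \emph{isospectral manifolds, rank rigidity, symmetric space, Brownian loop.}\smallskip

\nid MSC code: 58J53, 53C24, 58J65

\section{Introduction and main results}

\nid Two closed Riemannian manifolds are \emph{isospectral} when their Laplacians on functions have the same eigenvalues with the same multiplicities. The spectrum of a locally symmetric manifold is far from determining it. Building on Sunada \cite{Sunada} and Spatzier \cite{Spatzier}, McReynolds \cite{McR} found arbitrarily large isospectral families of closed manifolds modeled on the symmetric space $X$ of any non-compact simple Lie group; we call such manifolds \emph{$X$--manifolds}. Lubotzky--Samuels--Vishne \cite{LSV} found incommensurable examples, and Prasad--Rapinchuk \cite{PR09} studied when these can occur. In all of this work the manifolds are locally symmetric by construction or by hypothesis. Behind it lies the question of whether local symmetry can itself be heard. Our first result answers this in higher rank for analytic metrics of nonpositive curvature.

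\begin{thm}\label{Main}
Let $G$ be an absolutely simple Lie group of real rank at least two with symmetric space $X$, and let $N$ be a closed $X$--manifold. Then every closed, real analytic manifold of nonpositive sectional curvature that is isospectral to $N$ is locally symmetric.
\end{thm}

\nid Here absolutely simple means that the complexified Lie algebra is simple. Thus, for these groups, the families of \cite{McR} and \cite{LSV} cannot be enlarged by a non-symmetric analytic manifold of nonpositive curvature. We know of no earlier result of this kind in higher rank. Heat invariants detect constant curvature in dimension at most five \cite{Tanno}. Negatively curved locally symmetric metrics are determined by their spectra among nearby metrics (\cite{Sharafutdinov}, \cite{DDMO}), and Humbert \cite{Humbert} has a length spectrum theorem for pinched surfaces. Gromov's rigidity theorem \cite{BGS} does apply in higher rank, but it assumes that the fundamental groups are isomorphic, which isospectrality does not give.\smallskip\smallskip

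\nid The \emph{rank} of a nonpositively curved manifold is the least dimension of the space of parallel Jacobi fields along a geodesic. Our second result is a spectral form of the rank rigidity theorem of Ballmann \cite{Ballmann85} and Burns--Spatzier \cite{BS}. It places no condition on the group.

\begin{thm}\label{Rank}
Let $N$ be a closed locally symmetric manifold of non-compact type and rank at least two, and let $M$ be a closed, real analytic, nonpositively curved manifold isospectral to $N$. Then $M$ has rank at least two and its universal cover has no Euclidean factor. Consequently, either $M$ is locally symmetric or a finite cover of $M$ is a Riemannian product.
\end{thm}

\nid That $M$ cannot be negatively curved can be read from the orders of the singularities of the wave trace (\cite{DG}, \cite{DKV}). A manifold of rank one, however, may contain flats and totally geodesic submanifolds of higher rank, and their singularities could mask those of the isolated closed geodesics. We use a large time invariant instead.\smallskip\smallskip

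\nid Let $m_M(t)$ be the integral, over Brownian loops in $M$ of duration $t$, of the length of the closed geodesic homotopic to the loop. Let $v(M)$ be the speed of Brownian motion in the universal cover. Both are defined in Section \ref{Loops}, where we show that $m_M$ is a spectral invariant of analytic, nonpositively curved manifolds. Our last result shows that $m_M$ detects the rank.

\begin{thm}\label{Constant}
Let $M$ be a closed, smooth, nonpositively curved manifold of dimension at least two.
\begin{itemize}
\item[(a)] If $M$ is locally symmetric of non-compact type and rank at least two, then
\[ \liminf_{t\to\infty}\ (m_M(t)-v(M)t)>0. \]
\item[(b)] If $M$ has rank one, then $m_M(t)\leq v(M)t+O(1/t)$ as $t\to\infty$ through multiples of $3$.
\end{itemize}
\end{thm}

\nid Analyticity is used only in Proposition \ref{Separation}. We do not know how to remove it, and we do not treat the case where $N$ has rank one.

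\paragraph{Notation.}

Manifolds are connected. For a closed, nonpositively curved $n$--manifold $M$ we write $\wM$ for the universal cover, $\Gamma$ for the deck group, and $F$ for a bounded Borel fundamental domain containing a base point $o$. The Laplacian $\Delta$ is non-negative and $p_t$ is the kernel of $e^{-t\Delta}$ on $\wM$. For $\gamma$ in $\Gamma$, the convex function $d_\gamma(x)=d(x,\gamma x)$ attains its minimum $\ell(\gamma)$ on a set $\Min(\gamma)$. The geodesic segment from $x$ to $y$ is $[x,y]$. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Brownian loops}\label{Loops}

\nid In this section we define our invariants and show that the spectrum determines them.

\paragraph{1. The loop measure.}

Set
\[ \mu_t(\gamma)=\int_F p_t(x,\gamma x)\,dx,\qquad \Theta_\ell(t)=\sum_{\ell(\gamma)=\ell}\mu_t(\gamma),\qquad m_M(t)=\sum_\ell \ell\,\Theta_\ell(t). \]
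The measure $\mu_t$ on $\Gamma$ has total mass $\Tr e^{-t\Delta_M}$, which tends to $1$.\smallskip\smallskip

\nid Let $(B_t)_{t\in\R}$ be stationary Brownian motion on $M$ with generator $-\Delta$, lifted to $\wM$ so that $B_0\in F$. By the subadditive ergodic theorem, $d(B_0,B_s)/s$ converges almost surely and in mean to a constant $v(M)$. The comparison bound \cite{DGM}
\begin{equation}\label{Gauss}
p_t(x,y)\leq (4\pi t)^{-n/2}e^{-d(x,y)^2/4t}
\end{equation}
gives the unit time steps uniformly bounded exponential moments. Hence $\Ex\, d(B_0,B_s)^q=O(s^q)$ for each $q\geq 1$ and $s\geq 1$, and there is a constant $C_1$ with
\begin{equation}\label{Speed}
\Prb\Big(\max_{0\leq i\leq j}d(B_0,B_i)>C_1j\Big)\leq e^{-j}.
\end{equation}

\nid For $k\geq 2$ and $s=t/k$, let $\mathbf{L}$ be the measure on tuples $(\gamma,z_0,\dots,z_{k-1})$ in $\Gamma\times F\times\wM^{k-1}$ with density $\prod_{i=0}^{k-1}p_s(z_i,z_{i+1})$, where $z_{i+k}=\gamma z_i$. Its first marginal is $\mu_t$, and modulo $\Gamma$ it is invariant under shifting the index. The heat kernel of $M$ is $\vol(M)^{-1}(1+O(e^{-cs}))$. Summing over $\gamma$, we find for every non-negative $\Gamma$--invariant function $\Phi$ of $k$ points that
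\begin{equation}\label{Window}
\int\Phi(z_i,\dots,z_{i+k-1})\,d\mathbf{L}=(1+O(e^{-cs}))\,\Ex\,\Phi(B_0,B_s,\dots,B_{(k-1)s}).
\end{equation}
Taking $k=2$ and using $\ell(\gamma)\leq d(z_0,z_1)+d(z_1,z_2)$, we obtain
\begin{equation}\label{UpperLaw}
\mu_t\set{\gamma~:~\ell(\gamma)\geq (v(M)+\varepsilon)t}\longrightarrow 0\qquad\text{for every }\varepsilon>0.
\end{equation}

\paragraph{2. Separating the lengths.}

For smooth metrics the trace formulas of \cite{CdV} and \cite{DG} give only the small time asymptotics of $\Theta_\ell$. For analytic metrics, the standard theory of the analytic wave front set gives the whole function.

\begin{prop}\label{Separation}
Isospectral closed, real analytic, nonpositively curved manifolds have the same function $\Theta_\ell(t)$ for every $\ell\geq 0$.
\end{prop}

\begin{proof}
Let $w(\tau,x,y)$ be the kernel of $\cos(\tau\sqrt{\Delta})$ on $\wM$. It is supported in $d(x,y)\leq\abs{\tau}$ and solves the wave equation in both $(\tau,x)$ and $(\tau,y)$. By microlocal elliptic regularity and propagation of analytic singularities (\cite[Theorem 8.6.1]{Hormander}, \cite{Hormander71}), its analytic wave front set consists of covectors $(\sigma,\xi,\eta)$ with $\abs{\sigma}=\abs{\xi}=\abs{\eta}\neq 0$, and is invariant under both bicharacteristic flows. At $\tau=0$ the support condition forces $x=y$. Following one flow forward and the other back to $\tau=0$ then forces $\xi=-\eta$. So over $\tau>0$ the wave front set lies in the conormal bundle of the analytic hypersurface $\tau=d(x,y)$.

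Let $Z_\gamma$ be the centralizer of $\gamma$. The function $d_\gamma$ is proper on $Z_\gamma\backslash\wM$, because only finitely many conjugates of $\gamma$ move a point of $F$ by a given amount or less. Since $\sigma\neq0$ on the wave front set, we may restrict $w$ to $y=\gamma x$ and define
\[ W_\gamma(\tau)=\int_{Z_\gamma\backslash\wM}w(\tau,x,\gamma x)\,dx. \]
This is an even distribution supported in $\abs{\tau}\geq\ell(\gamma)$. By the rules for restricting and integrating analytic wave front sets \cite[\S 8.5]{Hormander}, it is analytic at each $\tau>0$ that is not a critical value of $d_\gamma$. By convexity, the only critical value is $\ell(\gamma)$.

Let $W_\ell$ be the sum of the $W_\gamma$ over the finitely many conjugacy classes of length $\ell$. The locally finite sum $\sum_\ell W_\ell$ is the wave trace $\Tr\cos(\tau\sqrt{\Delta_M})$. Given two isospectral manifolds, suppose that their $W_\ell$ are not all equal, and take the least $\ell$ for which they differ. The difference vanishes for $\abs{\tau}<\ell'$, where $\ell'>\ell$ is the next length of either manifold. It is analytic for $\tau>\ell$, so it vanishes identically, a contradiction.

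Finally, $e^{-t\Delta}=\int\phi(\tau)\cos(\tau\sqrt{\Delta})\,d\tau$ with $\phi(\tau)=(4\pi t)^{-1/2}e^{-\tau^2/4t}$. Write $\phi=\sum_j\phi_j$ by a uniform partition of unity, with $\phi_j$ even and supported in $j-1\leq\abs{\tau}\leq j+1$. The kernel attached to $\phi_j$ is supported in $d(x,y)\leq j+1$, and by Sobolev's inequality it is $O(e^{-cj^2})$. As $\Gamma$ grows at most exponentially, we may sum to get $\Theta_\ell(t)=\sum_j\ip{W_\ell,\phi_j}$.
\end{proof}

\nid In particular, such manifolds have the same lengths, the same distribution of $\ell(\gamma)$ under $\mu_t$, and the same function $m_M$.

\begin{lemma}\label{SmallTime}
Let $M$ and $N$ be as in Theorem \ref{Rank}, and let $\gamma'$ be a nontrivial element of $\pi_1(M)$. If $\Min(\gamma')$ contains a $k$--dimensional submanifold, then there is a $\gamma$ in $\pi_1(N)$ with $\ell(\gamma)=\ell(\gamma')$ and $\dim\Min(\gamma)\geq k$.
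\end{lemma}

\begin{proof}
The two manifolds have the same dimension $n$. As $t\to0$, the bound (\ref{Gauss}) is sharp up to a constant on compact sets. Put $\ell=\ell(\gamma')$. Within distance $\sqrt{t}$ of a compact piece of the submanifold we have $d_{\gamma'}\leq\ell+Ct$. Hence $\Theta_\ell(t)\geq ct^{-k/2}e^{-\ell^2/4t}$.

In a symmetric space, $\Min(\gamma)$ is a non-degenerate critical manifold of $d_\gamma$. Indeed, the kernel of the Hessian consists of the $\gamma$--invariant parallel Jacobi fields along an axis, and these integrate to parallel axes (compare \cite{DKV}). By (\ref{Gauss}) and Laplace's method, the class of $\gamma$ contributes $O(t^{-\dim\Min(\gamma)/2}e^{-\ell^2/4t})$ to $\Theta_\ell(t)$. Now apply Proposition \ref{Separation}.
\end{proof}

\paragraph{3. Broad plan.}

In a symmetric space of rank $r$, the translation vector of a long loop is nearly a Gaussian in $\R^r$ with mean of length $vt$. The $r-1$ transverse directions fluctuate by about $\sqrt{t}$, which adds a definite amount to the mean length. In rank one, a Brownian path stays a bounded mean distance from the geodesic joining its ends. One step of Birkhoff's curve shortening then makes the loop straight up to an error $O(1/t)$. These two statements and rank rigidity give Theorem \ref{Rank}. For Theorem \ref{Main} it remains to exclude products, which we do using the arithmeticity of $N$.

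\section{Loops in higher rank}

\nid In this section we prove Theorem \ref{Constant}(a). Let $N=\Gamma\backslash X$ be locally symmetric of non-compact type and rank $r\geq2$.

\paragraph{1. Random isometries.}

Let $G$ be $\Isom(X)$ or its identity component $G^0$, and let $K$ be the stabilizer of $o$. We use the Iwasawa decomposition $g=k\exp(H(g))u$ and the Cartan decomposition $g=k\exp(\kappa(g))k'$, where $H(g)\in\mathfrak{a}$ and $\kappa(g)$ is in the closed positive chamber. The metric identifies $\mathfrak{a}$ with its dual, and $\rho$ is half the sum of the positive roots, with multiplicities. For $\gamma$ in $G^0$, the Jordan projection $\lambda(\gamma)\in\mathfrak{a}$ satisfies $\abs{\lambda(\gamma)}=\ell(\gamma)$.\smallskip\smallskip

\nid We use the following linear representations (see \cite[Chapter 6]{BQ}). The first is $W_0=\bigwedge^{\dim\mathfrak{n}}\mathfrak{g}$, where $\mathfrak{n}$ is the sum of the positive root spaces. It is defined on all of $\Isom(X)$ and has highest weight $\chi_0=2\rho$. The others are Tits' representations $W_1,\dots,W_r$ of $G^0$, whose highest weights $\chi_1,\dots,\chi_r$ are positive multiples of the fundamental weights. Each has an inner product for which $K$ is orthogonal and $\mathfrak{a}$ is symmetric, and a one-dimensional highest weight space spanned by a unit vector $e$. Writing $\chi$ for the highest weight and $\spr$ for the spectral radius, we have
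\[ \log\norm{ge}=\chi(H(g)),\qquad\log\norm{g}=\chi(\kappa(g)),\qquad \log\spr(\gamma)=\chi(\lambda(\gamma))\quad(\gamma\in G^0). \]
Since $Ke\subset\pm K^0e$, the real analytic function $\ip{ke,e}$ does not vanish identically on any component of $K$. Hence, for Haar measure on $K$,
\begin{equation}\label{Angle}
\Prb(\abs{\ip{ke,e}}<\varepsilon)\leq C\varepsilon^c.
\end{equation}

\nid Let $g$ be random with the bi--$K$--invariant density $f_s(g)=p_s(o,go)$. The function $go\mapsto e^{\ip{\nu,H(g^{-1})}}$ is an eigenfunction of $-\Delta$ with eigenvalue $\abs{\nu}^2+2\ip{\nu,\rho}$. It follows that $H(g)$ is Gaussian with mean $2s\rho$ and covariance $2s\,\mathrm{Id}$. For $G=G^0$ we have
\[ 0\leq\chi_j(\kappa(g)-H(g))\leq-\log\abs{\ip{k'e,e}}. \]
By (\ref{Angle}), for each $\varepsilon>0$ we get $\abs{\kappa(g)-2s\rho}\leq\varepsilon s$ outside a set of probability $O(e^{-cs})$. Thus $v(N)=2\abs{\rho}$. As $\rho$ is regular, we also obtain the following for either choice of $G$. Outside a set of probability $O(e^{-cs})$,
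\begin{equation}\label{RankOneOperator}
g/\norm{g}=\ip{u',\cdot\,}u+O(e^{-cs}),
\end{equation}
where $u=ke$ and $u'=k'^{-1}e$ for independent Haar distributed $k$ and $k'$.

\paragraph{2. Loops in the group.}

Suppose $\Gamma\subset G$ and put $s=t/5$. Choose $x$ in a fundamental domain for $\Gamma\backslash G$, an element $\gamma$ of $\Gamma$, and a factorization $x^{-1}\gamma x=g_1\cdots g_5$, with weight $\prod f_s(g_i)$. This defines a cyclically invariant measure $\mathbf{L}'$ on $G^5$, under which class functions of $g_1\cdots g_5$ are distributed as under $\mu_t$. Exactly as in (\ref{Window}), any four of the $g_i$ have the law of independent variables with density $f_s$, up to a factor $1+O(e^{-cs})$.\smallskip\smallskip

\nid With indices modulo $5$, put $H_i=H(g_ig_{i+1})-H(g_{i+1})$. This equals $H(g_ik)$, where $k\in K$ depends only on $g_{i+1}$. Any two of the $H_i$ involve at most four of the $g_i$. So, up to the same factor, the $H_i$ are pairwise independent Gaussians with mean $2s\rho$ and covariance $2s\,\mathrm{Id}$. The next lemma is an instance of Benoist's estimates for products of proximal elements \cite{BQ}.

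\begin{lemma}\label{Proximal}
For each of the above representations of $G$, the difference
\[ \log\spr(g_1\cdots g_5)-\sum_i\chi(H_i) \]
tends to zero in $L^1(\mathbf{L}')$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix the exponent $c$ in the error term of (\ref{RankOneOperator}). Outside a set of exponentially small measure, (\ref{RankOneOperator}) holds for each $g_i$, and by (\ref{Angle}) the numbers $\abs{\ip{u_i',u_{i+1}}}$ and $\abs{\ip{u_i',e}}$ all exceed $e^{-cs/100}$. There we have, up to factors $1+O(e^{-cs/2})$,
\[ \spr(g_1\cdots g_5)=\prod_i\norm{g_i}\abs{\ip{u_i',u_{i+1}}},\qquad e^{\chi(H_i)}=\frac{\norm{g_ig_{i+1}e}}{\norm{g_{i+1}e}}=\norm{g_i}\abs{\ip{u_i',u_{i+1}}}. \]
On the exceptional set the difference is at most $C\sum_i d(o,g_io)$, whose $L^2$ norm is $O(t)$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\paragraph{3. Proof of Theorem \ref{Constant}(a).}

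For $\gamma$ in $\Isom(X)$ put
\[ \eta(\gamma)=\ell(\gamma)-\frac{\log\spr_{W_0}(\gamma)}{2\abs{\rho}}. \]
For $\gamma$ in $G^0$ this is $\abs{\lambda(\gamma)}-\ip{\lambda(\gamma),\rho}/\abs{\rho}$. Passing to a power of $\gamma$, we see that $\eta\geq0$ everywhere. By Lemma \ref{Proximal}, the integral of $\log\spr_{W_0}$ against $\mu_t$ is $4\abs{\rho}^2t+o(1)$. Therefore
\[ m_N(t)=2\abs{\rho}t+\int\eta\,d\mu_t+o(1). \]
It remains to bound the integral below. Its part over $\Gamma_0=\Gamma\cap G^0$ is the corresponding integral for $\Gamma_0\backslash X$ divided by $[\Gamma:\Gamma_0]$. So we may assume that $\Gamma\subset G^0$.\smallskip\smallskip

\nid As $r\geq2$, some linear combination $\nu$ of $\chi_0$ and $\chi_1$ is a unit vector orthogonal to $\rho$. By Lemma \ref{Proximal}, $\nu(\lambda(\gamma))-\sum_i\nu(H_i)$ tends to zero in measure. By pairwise independence the sum has second moment $2t+o(1)$, and its fourth moment is $O(t^2)$. The Paley--Zygmund inequality gives $\abs{\nu(\lambda(\gamma))}\geq\sqrt{t}/2$ on a set whose measure is bounded below. By (\ref{UpperLaw}) we may also require $\ell(\gamma)\leq3\abs{\rho}t$. On this set
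\[ \eta(\gamma)\geq\frac{\nu(\lambda(\gamma))^2}{2\ell(\gamma)}\geq\frac{1}{24\abs{\rho}}.\qquad\qed \]

\section{Loops in rank one}

\nid In this section $M$ is smooth, of rank one, and of dimension at least two. We write $v=v(M)$.

\subsection{Geometric prerequisites}

\paragraph{1. Contracting axes.}

The group $\Gamma$ contains an element whose axis bounds no flat half plane, and it contains a non-abelian free group. Moreover, we can find conjugates $a_1,\dots,a_{256}$ of this element whose axes $c_1,\dots,c_{256}$ have $512$ distinct endpoints at infinity \cite[Chapter III, \S 3]{BallmannBook}.\smallskip\smallskip

\nid For a segment $\sigma$ parametrized by arc length, let $\pi_\sigma(x)$ be the parameter of the point of $\sigma$ nearest to $x$. This function is $1$--Lipschitz. By Bestvina--Fujiwara \cite[\S 3 and Theorem 5.4]{BF}, there is a $D$ such that the following holds for every segment $\sigma$ in a translate of one of the axes.
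\begin{itemize}
\item[(P1)] If $\abs{\pi_\sigma(x)-\pi_\sigma(y)}\geq D$, then $[x,y]$ passes within $D$ of $\sigma(\pi_\sigma(x))$ and of $\sigma(\pi_\sigma(y))$.
\end{itemize}
This has the following consequence.
\begin{itemize}
\item[(P2)] If $z\in[x,y]$, then $\pi_\sigma(z)$ lies within $D$ of the interval between $\pi_\sigma(x)$ and $\pi_\sigma(y)$.
\end{itemize}
Otherwise, by (P1), the point $z$ would lie between a point within $D$ of $\sigma(\pi_\sigma(x))$ and a point within $D$ of $\sigma(\pi_\sigma(y))$. By convexity it would be within $D$ of the corresponding subsegment of $\sigma$, a contradiction.

\paragraph{2. Markers.}

Let $R=\max_j d(o,c_j(0))$. Choose $E\geq D$ so large that the $512$ points $c_j(\pm E)$ are more than $4D+6R$ apart. Then choose a common power $s_j$ of the $a_j$ whose translation length $L$ exceeds $2(E+R+4D)$, and put $S=\set{s_j}$.\smallskip\smallskip

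\nid A \emph{marker} is a pair $(g,s_j)$ with $g\in\Gamma$. We identify it with the segment $\sigma=gc_j[0,L]$, and we call $go$ and $gs_jo$ its \emph{ends}. They are within $R$ of the endpoints of $\sigma$. A point $x$ is \emph{behind} $\sigma$ if $\pi_\sigma(x)\leq E$, and \emph{in front of} $\sigma$ if $\pi_\sigma(x)\geq L-E$. A pair of markers $\sigma,\tau$ is \emph{aligned} if both ends of $\sigma$ are behind $\tau$ and both ends of $\tau$ are in front of $\sigma$.

\begin{lemma}\label{Schottky}
Let $x\in\wM$. For all but at most one $s$ in $S$, the point $x$ is behind $(1,s)$. For all but at most one $s$ in $S$, the point $sx$ is in front of $(1,s)$. Consequently, for fixed $w\in\Gamma$ and independent uniform $s,s'\in S$, the pair $(1,s),(sw,s')$ fails to be aligned with probability at most $1/64$.
\end{lemma}

\begin{proof}
If $x$ is not behind $(1,s_j)$, then by (P1) and convexity $[o,x]$ has a point within $D+R$ of $c_j(E)$. Its distance from $o$ is within $D+2R$ of $E$. If this happened for two values of $j$, the two points $c_j(E)$ would be within $4D+6R$ of each other. The second assertion is the same with $c_j(-E)$. Alignment consists of four conditions, and each fails for at most one value of one letter once the other letter is fixed.
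\end{proof}

\nid The next lemma is a form of Behrstock's inequality \cite{Behrstock}.

\begin{lemma}\label{Chain}
Suppose that consecutive markers in $\sigma_1,\dots,\sigma_k$ are aligned, that $x$ is behind $\sigma_1$, and that $\pi_{\sigma_k}(y)>L/2$. Then $[x,y]$ passes within $C_0=D+E+R$ of the first end of $\sigma_1$.
\end{lemma}

\begin{proof}
By induction and (P1), it suffices to show that if $\sigma,\tau$ are aligned and $\pi_\tau(y)>L/2$, then $\pi_\sigma(y)>L/2$. By (P2), we have $\pi_\tau\leq C_0$ on $\sigma$ and $\pi_\sigma\geq L-C_0$ on $\tau$. Suppose that $\pi_\sigma(y)\leq L/2$, and let $u$ be the first end of $\tau$. By (P1), the segment $[y,u]$ contains a point $z$ within $D$ of $\tau(\pi_\tau(y))$ and a point $z'$ within $D$ of $\sigma(\pi_\sigma(y))$.

If $z\in[z',u]$, then (P2) gives $\pi_\tau(z)\leq C_0+2D$, whereas $\pi_\tau(z)>L/2-D$. If $z'\in[z,u]$, then (P2) gives $\pi_\sigma(z')\geq L-C_0-2D$, whereas $\pi_\sigma(z')\leq L/2+D$. Both contradict $L>2(C_0+3D)$.
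\end{proof}

\subsection{Brownian paths and geodesics}

\nid Proposition \ref{Deviation} below is a Brownian version of the deviation inequalities known for random walks (Mathieu--Sisto \cite{MS}, Choi \cite{Choi}). We give a direct proof by a variant of Gou\"ezel's method of pivots \cite{Gouezel}.

\begin{lemma}\label{Pivot}
Fix $x,y'\in\wM$ and $w_0,\dots,w_{k-1}\in\Gamma$. Let $b_1,\dots,b_k$ be independent uniform elements of $S$, and put
\[ g_i=w_0b_1w_1\cdots b_{i-1}w_{i-1},\qquad y=g_kb_ky'. \]
With probability at least $1-2^{-k}$, the segment $[x,y]$ passes within $C_0$ of one of the points $g_io$.
\end{lemma}

\begin{proof}
List the markers $\sigma_i=(g_i,b_i)$ in order. Apply the following deletions, by any fixed rule, for as long as possible.
\begin{itemize}
\item Delete two neighbors in the list that are not aligned.
\item Delete the first entry if $x$ is not behind it.
\item Delete the last entry if $y$ is not in front of it.
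\end{itemize}
If some marker survives, Lemma \ref{Chain} gives the conclusion.

If none survives, record for each index whether it was the left member of a deleted pair, the right member, a deleted first entry, or a deleted last entry. There are at most $4^k$ records. The deleted pairs do not cross, so a record determines them.

For each record that occurs, fix one sequence of deletions producing it, and reveal the letters $b_i$ in that order. The condition for deleting a pair $\sigma_i,\sigma_j$ involves only $b_i,\dots,b_j$. The condition for deleting $\sigma_i$ as first entry involves only $b_1,\dots,b_i$, and as last entry only $b_i,\dots,b_k$. In each case all of these letters have already been revealed, except those being deleted. By Lemma \ref{Schottky}, each condition holds with conditional probability at most $1/64$. There are at least $k/2$ deletions, so the total probability is at most $4^k64^{-k/2}=2^{-k}$.
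\end{proof}

\begin{prop}\label{Deviation}
The fourth moment of $d(B_0,[B_{-a},B_b])$ is bounded independently of the integers $a,b\geq0$.
\end{prop}

\begin{proof}
Write $B_i=h_ix_i$ with $h_i\in\Gamma$ and $x_i\in F$, for $i\geq0$. Given $B_{-a}$ and all the $x_i$, the increments $h_{i-1}^{-1}h_i$ are independent, with laws proportional to $h\mapsto p_1(x_{i-1},hx_i)$. These laws dominate $\theta$ times the uniform measure on $S$, for a fixed $\theta>0$. We may therefore select the times $i$ independently with probability $\theta$, in such a way that the increment at a selected time is uniform in $S$.

Let $j\leq b$. Outside probability $O(e^{-cj})$, there are at least $k=\lceil\theta j/2\rceil$ selected times in $[1,j]$. Condition on everything except the increments at the first $k$ of them, and apply Lemma \ref{Pivot}. Outside probability $O(e^{-cj})$ we obtain
\[ d(B_0,[B_{-a},B_b])\leq C+\max_{0\leq i\leq j}d(B_0,B_i). \]
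For $j>b$ this inequality is trivial. By (\ref{Speed}), the distance has an exponential tail, uniformly in $a$ and $b$.
\end{proof}

\nid We also need a partial converse to (\ref{UpperLaw}).

\begin{lemma}\label{LowerLaw}
For every $\varepsilon>0$, we have $\liminf_{t\to\infty}\mu_t\set{\gamma~:~\ell(\gamma)\geq(v-\varepsilon)t}>0$.
\end{lemma}

\begin{proof}
Let $g\in\Gamma$. By Lemma \ref{Schottky}, there are $s,s'\in S$ such that, with $\gamma=gss'$, consecutive markers in the periodic sequence
\[ \dots,(\gamma^ig,s),\ (\gamma^igs,s'),\ (\gamma^{i+1}g,s),\dots \]
are aligned. The point $\gamma^io$ is the second end of $(\gamma^{i-1}gs,s')$. By Lemma \ref{Chain}, the segment $[o,\gamma^ko]$ passes within $C_0$ of $go$ for all $k\geq1$. As $d(go,\gamma o)$ is bounded,
\[ d(o,\gamma^ko)\geq d(o,go)+d(o,\gamma^{k-1}o)-C. \]
Hence $\ell(\gamma)\geq d(o,go)-C$. The semigroup property gives $\mu_t(\gamma)\geq c\,\Prb(B_{t-1}\in gF)$, and the map $g\mapsto\gamma$ is at most $\abs{S}^2$ to one. Since $d(B_0,B_t)/t\to v$, the lemma follows.
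\end{proof}

\subsection{Proof of Theorem \ref{Constant}(b)}

\paragraph{1. Shortening the loop.}

Let $t=3s$ with $s$ an integer, and take $k=3$ in the definition of $\mathbf{L}$. Let $y_i$ be the midpoint of $[z_i,z_{i+1}]$. As $y_3=\gamma y_0$, we have $\ell(\gamma)\leq\sum_{i=0}^2d(y_i,y_{i+1})$. Each term depends on three consecutive points, so (\ref{Window}) gives
\[ m_M(t)\leq3(1+O(e^{-cs}))\,\Ex\,d(y_0,y_1). \]
Here and from now on, $z_i=B_{is}$ and the $y_i$ are the corresponding midpoints. It suffices to prove that
\begin{equation}\label{Goal}
\Ex\,d(y_0,y_1)\leq vs+O(1/s).
\end{equation}

\paragraph{2. The angle at a midpoint.}

Fix $j\geq3$ and put
\[ \delta=d(z_1,[z_0,z_2]),\qquad\delta'=d(z_2,[z_1,z_j]),\qquad\beta=\pi-\angle_{y_1}(y_0,z_j). \]
Let $p$ be the point of $[z_0,z_2]$ nearest to $z_1$. By convexity, $y_0$ and $y_1$ are within $\delta/2$ of the midpoints of $[z_0,p]$ and $[p,z_2]$. So $d(z_1,[y_0,y_1])\leq3\delta/2$. In the same way, $d(z_2,[y_1,z_j])\leq3\delta'/2$.\smallskip\smallskip

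\nid Comparison with the Euclidean plane shows that $\angle_y(z,w)\leq\pi\,d(z,[y,w])/d(y,z)$ for any three points. The directions from $y_1$ to $z_1$ and to $z_2$ are opposite. Therefore
\[ \beta\leq\angle_{y_1}(z_1,y_0)+\angle_{y_1}(z_2,z_j)\leq\frac{3\pi(\delta+\delta')}{d(z_1,z_2)}. \]
The distance to $z_j$ is a convex function, so $d(y_0,z_j)\geq d(y_1,z_j)+d(y_0,y_1)\cos\beta$. That is,
\begin{equation}\label{Defect}
d(y_0,y_1)\leq d(y_0,z_j)-d(y_1,z_j)+d(y_0,y_1)(1-\cos\beta).
\end{equation}

\paragraph{3. Taking expectations.}

As $\Gamma$ is not amenable, the spectrum of $\wM$ is bounded away from zero \cite{Brooks}. So $p_s(x,\cdot)$ decays exponentially in $L^2$, uniformly in $x$. By Cauchy--Schwarz and the exponential bound on the volume of balls, there is an $\varepsilon>0$ with $\Prb(d(z_1,z_2)<\varepsilon s)=O(e^{-cs})$.\smallskip\smallskip

\nid This event contributes an exponentially small amount to the mean of the last term of (\ref{Defect}). Off this event, that term is at most $Cs^{-2}d(y_0,y_1)(\delta+\delta')^2$. By Cauchy--Schwarz and Proposition \ref{Deviation}, its mean is $O(1/s)$, uniformly in $j$.\smallskip\smallskip

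\nid Put $A_j=\Ex\,d(y_0,z_j)$. By stationarity, the mean of $d(y_0,z_j)-d(y_1,z_j)$ is $A_j-A_{j-1}$. Since $A_j/j\to vs$, we have $\liminf_j(A_j-A_{j-1})\leq vs$. This proves (\ref{Goal}). \qed

\section{Proof of Theorem \ref{Rank}}

\nid Suppose that $M$ has rank one. By Proposition \ref{Separation}, the distribution of $\ell(\gamma)$ under $\mu_t$ is the same for $M$ and $N$. Applying Lemma \ref{LowerLaw} to $M$ and (\ref{UpperLaw}) to $N$, we get $v(M)\leq v(N)$. By Theorem \ref{Constant}(b),
\[ m_N(t)=m_M(t)\leq v(N)t+O(1/t) \]
along multiples of $3$. This contradicts Theorem \ref{Constant}(a), so $M$ has rank at least two.\smallskip\smallskip

\nid If $\wM$ had a Euclidean de Rham factor, then $\pi_1(M)$ would contain a nontrivial $\gamma'$ with $\Min(\gamma')=\wM$, by Eberlein \cite{Eberlein}. By Lemma \ref{SmallTime}, $\pi_1(N)$ would also contain a nontrivial isometry of constant displacement. A symmetric space of non-compact type has none.\smallskip\smallskip

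\nid Finally, rank rigidity (\cite{Ballmann85}, \cite{BS}) shows that a closed, nonpositively curved manifold whose universal cover has no Euclidean factor is finitely covered by a Riemannian product of manifolds of rank one and a locally symmetric manifold. As $M$ does not have rank one, the last assertion follows. \qed

\section{Products}

\nid In this section we prove Theorem \ref{Main}. By Theorem \ref{Rank}, it suffices to show that no finite cover of $M$ is a product. Let $N=\Gamma\backslash X$ have dimension $n$ and rank $r$, and put $\Gamma_0=\Gamma\cap\Isom(X)^0$.

\subsection{Arithmetic prerequisites}

\paragraph{1. Lengths and eigenvalues.}

By Margulis' arithmeticity theorem \cite{Margulis}, $\Gamma_0$ is a Zariski dense arithmetic subgroup of $\mathbf{G}(k)$, where $k\subset\R$ is a number field and $\mathbf{G}$ is an absolutely simple adjoint $k$--group. For each $\gamma$ in $\Gamma_0$, fix a maximal $k$--torus $T_\gamma$ containing it and an enumeration of the roots $\alpha$ of $T_\gamma$. Put $x(\gamma)=(\log\abs{\alpha(\gamma)})_\alpha$. After scaling the metrics, $\ell(\gamma)$ is the Euclidean norm $\abs{x(\gamma)}$ (see \cite[\S 8]{PR09}). The numbers $\abs{\alpha(\gamma)}$ are algebraic, of bounded degree, and of height at most $e^{C\ell(\gamma)}$.\smallskip\smallskip

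\nid Let $E_\gamma$ be the rational character space of $T_\gamma$. Evaluation at $\gamma$ is a map
\[ \ev_\gamma\colon E_\gamma\longrightarrow\overline{\Q}^\times\otimes\Q \]
of modules over the absolute Galois group of $k$. We call $\gamma$ \emph{singular} if $\alpha(\gamma)=1$ for some root. In that case $\ev_\gamma$ is not injective. If $\gamma$ is not singular, then $\Min(\gamma)$ is a flat, and so has dimension at most $r$.\smallskip\smallskip

\nid We call a non-singular $\gamma$ \emph{generic} if the Galois group acts on $E_\gamma$ through a group containing the Weyl group. Then $E_\gamma$ is absolutely irreducible and $\ev_\gamma$ is injective. Prasad--Rapinchuk \cite{PR17} proved that the generic elements contain a coset $\gamma_0\Lambda$ of a finite index subgroup $\Lambda$ of $\Gamma_0$.

\begin{lemma}\label{Many}
For large $R$, the generic elements with $\ell(\gamma)\leq R$ give at least $e^{cR}$ distinct vectors $x(\gamma)$.
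\end{lemma}

\begin{proof}
Choose a prime $\mathfrak{p}$ of $k$ at which $\Ad\Gamma_0$ is integral. By Zariski density, the analytic function $\delta\mapsto\Tr\Ad(\gamma_0\delta)$ is not locally constant on the $\mathfrak{p}$--adic closure of $\Lambda$. So it takes at least $ce^{cj}$ values modulo $\mathfrak{p}^j$. By property (T), the reductions of $\Lambda$ modulo $\mathfrak{p}^j$ are expanders and have diameter $O(j)$. Hence the generic elements of length at most $R$ have at least $e^{cR}$ distinct traces.

For generic $\gamma$, choose a root with $\abs{\alpha(\gamma)}\neq1$. The Galois orbit of $\alpha+\bar\alpha$ generates a sublattice of bounded index in the root lattice. So a bounded power of each eigenvalue of $\Ad\gamma$ is a monomial, with bounded exponents, in the conjugates of $\abs{\alpha(\gamma)}^2$. Thus $x(\gamma)$ determines the trace up to boundedly many possibilities.
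\end{proof}

\nid The next lemma is a quantitative form of the weak commensurability arguments of \cite{PR09}.

\begin{lemma}\label{Galois}
Let $\gamma$ be generic, let $\gamma_1\in\Gamma_0$ be arbitrary, and let $\gamma_2\in\Gamma_0$ be singular. Suppose that
\[ 0\neq\ip{x(\gamma),w}=\ip{x(\gamma_1),w_1}+\ip{x(\gamma_2),w_2} \]
for rational vectors $w,w_1,w_2$. Then $\ip{x(\gamma_2),w_2}=0$, and $\ell(\gamma_1)/\ell(\gamma)$ lies in a set of bounded size that depends only on $w$ and $w_1$.
\end{lemma}

\begin{proof}
Let $\psi=\sum_\alpha w_\alpha(\alpha+\bar\alpha)\in E_\gamma$, and define $\psi_1,\psi_2$ in the same way. The hypothesis says that
\[ 0\neq\ev_\gamma(\psi)=\ev_{\gamma_1}(\psi_1)+\ev_{\gamma_2}(\psi_2). \]
Project to the isotypic component of $E_\gamma$. The image of $\ev_{\gamma_2}$ has dimension less than $\dim E_\gamma$, so it projects to zero. Hence the image of $\ev_{\gamma_1}$ has $E_\gamma$ as a constituent. By dimension, $\ev_{\gamma_1}$ is injective and $E_{\gamma_1}\cong E_\gamma$. It follows that $\ev_\gamma(\psi)=\ev_{\gamma_1}(\psi_1)$ and $\ev_{\gamma_2}(\psi_2)=0$.

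The irreducible images of $\ev_\gamma$ and $\ev_{\gamma_1}$ meet, so they coincide. Then $\ev_\gamma^{-1}\ev_{\gamma_1}$ is a Galois isomorphism taking $\psi_1$ to $\psi$. By absolute irreducibility it is a similarity for the Killing forms, of ratio $\abs{\psi}/\abs{\psi_1}$. Passing to dual norms gives $\ell(\gamma_1)=\ell(\gamma)\abs{\psi}/\abs{\psi_1}$. This ratio depends only on $w$, $w_1$, the enumerations of the roots, and the action of complex conjugation on them.
\end{proof}

\paragraph{2. Counting logarithms.}

The following is the usual combination of the theorems of Pila--Wilkie \cite{PW} and Ax \cite{Ax}.

\begin{lemma}\label{Counting}
Let $Z\subset\R^m$ be a real algebraic set of bounded degree, and fix $d$ and $\varepsilon>0$. Consider the points $p$ of $Z$ for which every $e^{p_i}$ is algebraic of degree at most $d$ and height at most $T$. They are covered by $O(T^\varepsilon)$ affine subspaces that are contained in $Z$ and parallel to rational subspaces. The implied constant is uniform in $Z$.
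\end{lemma}

\begin{proof}
The sets $\exp(Z)$ form a definable family in the o-minimal structure $\R_{\exp}$. By Pila's form of the counting theorem \cite[Theorem 3.6]{Pila}, the points $e^p$ lie in $O(T^\varepsilon)$ blocks contained in $\exp(Z)$ and drawn from finitely many definable families. A block is a connected definable manifold contained in a semialgebraic set of the same dimension. By analytic cell decomposition \cite{vdDM}, each block lies in the closure of boundedly many connected analytic cells $Y$ of full dimension in it.

Let $A$ be the smallest affine subspace that contains $\log Y$ and is parallel to a rational subspace. By Ax's theorem, the functions $p_i$ and $e^{p_i}$ on $Y$ generate a field of transcendence degree at least $\dim A+\dim Y$. The $e^{p_i}$ contribute only $\dim Y$. So $\log Y$ is Zariski dense in $A$, and $A\subset Z$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}

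\paragraph{1. Two quadratic equations.}

Suppose that $M_1\times M_2$ is a finite cover of $M$, with $\dim M_1\geq\dim M_2>0$. Choose integers $i,j\geq1$ such that $i$th powers in $\pi_1(M)$ lie in $\pi_1(M_1)\times\pi_1(M_2)$ and $j$th powers in $\Gamma$ lie in $\Gamma_0$. Fix a nontrivial $\delta_0$ in $\pi_1(M_2)$.\smallskip\smallskip

\nid Let $\gamma$ be generic. Since $M$ and $N$ have the same lengths, there is a pair $(\delta_1,\delta_2)$ with $\ell(\delta_1)^2+\ell(\delta_2)^2=i^2\ell(\gamma)^2$. For the same reason, there are $\gamma_1,\gamma_2,\gamma_3$ in $\Gamma_0$ whose lengths are $j$ times those of
\[ (\delta_1,1),\qquad(1,\delta_2),\qquad(\delta_1,\delta_0). \]
We can take $\gamma_2$ singular. This is clear if $\delta_2=1$. Otherwise $\Min(1,\delta_2)$ contains a submanifold of dimension $\dim M_1+1>n/2\geq r$, and Lemma \ref{SmallTime} applies. Writing $x=x(\gamma)$ and $x_a=x(\gamma_a)$, we have
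\begin{equation}\label{Quadrics}
\abs{x_1}^2+\abs{x_2}^2=q\abs{x}^2,\qquad\abs{x_3}^2-\abs{x_1}^2=b,
\end{equation}
where $q=(ij)^2$ and $b=j^2\ell(\delta_0)^2>0$ do not depend on $\gamma$.

\paragraph{2. Too few lengths.}

Fix $\varepsilon>0$. By Lemma \ref{Counting}, the points $(x,x_1,x_2,x_3)$ with $\ell(\gamma)\leq R$ lie in $O(e^{\varepsilon R})$ affine subspaces on which (\ref{Quadrics}) holds identically. Consider one of them, and fix a rational basis of its direction $V$. Differentiating (\ref{Quadrics}) along a basis vector $(w,w_1,w_2,w_3)$ gives
\[ \ip{x,qw}=\ip{x_1,w_1}+\ip{x_2,w_2},\qquad\ip{x_3,w_3}=\ip{x_1,w_1}. \]
Two values of $x$ on the subspace differ by a vector in the first projection of $V$. So at most one value of $x$ is orthogonal to that projection. For every other value, some basis vector has $\ip{x,w}\neq0$.\smallskip\smallskip

\nid By Lemma \ref{Galois}, the ratio $\abs{x_1}/\abs{x}$ then takes boundedly many values, and $\ip{x_2,w_2}=0$. Hence $\ip{x,qw}=\ip{x_3,w_3}$, and the same lemma shows that $\abs{x_3}/\abs{x}$ takes boundedly many values. Since $b\neq0$, the second equation in (\ref{Quadrics}) leaves boundedly many values for $\abs{x}$ on the subspace. Thus the generic elements with $\ell(\gamma)\leq R$ have only $O(e^{\varepsilon R})$ distinct lengths.\smallskip\smallskip

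\nid A sphere contains no line. By Lemma \ref{Counting} again, each of these lengths accounts for $O(e^{\varepsilon R})$ vectors $x(\gamma)$. So there are $O(e^{2\varepsilon R})$ such vectors in all, which for small $\varepsilon$ contradicts Lemma \ref{Many}. Therefore no finite cover of $M$ is a product, and $M$ is locally symmetric by Theorem \ref{Rank}. \qed

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. \textbf{93} (1971), 252--268.

\bibitem{Ballmann85} W. Ballmann, \emph{Nonpositively curved manifolds of higher rank}, Ann. of Math. \textbf{122} (1985), 597--609.

\bibitem{BallmannBook} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, Birkh\"auser, 1995.

\bibitem{BGS} W. Ballmann, M. Gromov, and V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.

\bibitem{Behrstock} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. \textbf{10} (2006), 1523--1578.

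\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BF} M. Bestvina and K. Fujiwara, \emph{A characterization of higher rank symmetric spaces via bounded cohomology}, Geom. Funct. Anal. \textbf{19} (2009), 11--40.

\bibitem{Brooks} R. Brooks, \emph{The fundamental group and the spectrum of the Laplacian}, Comment. Math. Helv. \textbf{56} (1981), 581--598.

\bibitem{BS} K. Burns and R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES \textbf{65} (1987), 35--59.

\bibitem{Choi} I. Choi, \emph{Random walks and contracting elements I: deviation inequality and limit laws}, Compos. Math. (2025).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Spectre du laplacien et longueurs des g\'eod\'esiques p\'eriodiques II}, Compositio Math. \textbf{27} (1973), 159--184.

\bibitem{DGM} A. Debiard, B. Gaveau, and E. Mazet, \emph{Th\'eor\`emes de comparaison en g\'eom\'etrie riemannienne}, Publ. Res. Inst. Math. Sci. \textbf{12} (1976), 391--425.

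\bibitem{DDMO} J. DeWitt, S. Durham, J. Marshall Reber, and T. A. O'Hare, \emph{A finite Livshits theorem and local length spectrum rigidity}, arXiv:2609.23762.

\bibitem{vdDM} L. van den Dries and C. Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994), 19--56.

\bibitem{DG} J. J. Duistermaat and V. W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975), 39--79.

\bibitem{DKV} J. J. Duistermaat, J. A. C. Kolk, and V. S. Varadarajan, \emph{Spectra of compact locally symmetric manifolds of negative curvature}, Invent. Math. \textbf{52} (1979), 27--93.

\bibitem{Eberlein} P. Eberlein, \emph{Euclidean de Rham factor of a lattice of nonpositive curvature}, J. Differential Geom. \textbf{18} (1983), 209--220.

\bibitem{Gouezel} S. Gou\"ezel, \emph{Exponential bounds for random walks on hyperbolic spaces without moment conditions}, Tunis. J. Math. \textbf{4} (2022), 635--671.

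\bibitem{Hormander71} L. H\"ormander, \emph{Uniqueness theorems and wave front sets for solutions of linear differential equations with analytic coefficients}, Comm. Pure Appl. Math. \textbf{24} (1971), 671--704.

\bibitem{Hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Humbert} T. Humbert, \emph{Local unmarked length spectrum rigidity for hyperbolic surfaces}, arXiv:2609.29188.

\bibitem{LSV} A. Lubotzky, B. Samuels, and U. Vishne, \emph{Division algebras and noncommensurable isospectral manifolds}, Duke Math. J. \textbf{135} (2006), 361--379.

\bibitem{Margulis} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{MS} P. Mathieu and A. Sisto, \emph{Deviation inequalities for random walks}, Duke Math. J. \textbf{169} (2020), 961--1036.

\bibitem{McR} D. B. McReynolds, \emph{Isospectral locally symmetric manifolds}, Indiana Univ. Math. J. \textbf{63} (2014), 533--549.

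\bibitem{Pila} J. Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\mathbf{C}^n$}, Ann. of Math. \textbf{173} (2011), 1779--1840.

\bibitem{PW} J. Pila and A. J. Wilkie, \emph{The rational points of a definable set}, Duke Math. J. \textbf{133} (2006), 591--616.

\bibitem{PR09} G. Prasad and A. S. Rapinchuk, \emph{Weakly commensurable arithmetic groups and isospectral locally symmetric spaces}, Publ. Math. IH\'ES \textbf{109} (2009), 113--184.

\bibitem{PR17} G. Prasad and A. S. Rapinchuk, \emph{Generic elements of a Zariski-dense subgroup form an open subset}, Trans. Moscow Math. Soc. \textbf{78} (2017), 299--314.

\bibitem{Sharafutdinov} V. A. Sharafutdinov, \emph{Local audibility of a hyperbolic metric}, Siberian Math. J. \textbf{50} (2009), 929--944.

\bibitem{Spatzier} R. J. Spatzier, \emph{On isospectral locally symmetric spaces and a theorem of von Neumann}, Duke Math. J. \textbf{59} (1989), 289--294.

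\bibitem{Sunada} T. Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. \textbf{121} (1985), 169--186.

\bibitem{Tanno} S. Tanno, \emph{Eigenvalues of the Laplacian of Riemannian manifolds}, T\^ohoku Math. J. \textbf{25} (1973), 391--403.

\end{thebibliography}

\end{document}
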